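\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb C)}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\MM}{\mathbb M}
\newcommand{\GG}{\mathbb G}
\newcommand{\UU}{\mathcal U}
\newcommand{\dP}{d_{\mathcal P}}

\title[Uniform models for depth-one foliations]{Uniform biLipschitz models for end-periodic mapping tori and depth-one foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We build a combinatorial model for the compactified mapping torus of a strongly irreducible end-periodic homeomorphism, and for every closed $3$-manifold with a depth-one foliation whose monodromies are strongly irreducible. We prove that the model is biLipschitz homeomorphic to the hyperbolic manifold, with a constant depending only on capacity. This extends the model theorem of Brock, Canary, and Minsky from fibrations to these foliations, as proposed by Field, Kent, Leininger, and Loving. As applications, we identify all short geodesics of the mapping torus, estimate their lengths from above and below, and estimate the volumes of the closed manifolds.
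\end{abstract}

\maketitle

\section{Introduction}

Mostow rigidity says that the monodromy of a fibered hyperbolic $3$-manifold determines its geometry, and the model theorem of Minsky \cite{Min} and Brock--Canary--Minsky \cite{BCM} says how. From a path in the pants graph of the fiber one assembles a manifold out of standard \emph{blocks}, one for each move, and solid tori called \emph{tubes}, one for each curve. This model is biLipschitz homeomorphic to the hyperbolic manifold, with a constant that depends only on the fiber.

After fibrations, the simplest taut foliations are those of depth one. Cutting along the compact leaves produces compactified mapping tori $\overline M_f$ of end-periodic homeomorphisms $f\colon S\to S$ of infinite-type surfaces. If $f$ is strongly irreducible, then $\overline M_f$ has a unique hyperbolic metric with totally geodesic boundary. Field--Kim--Leininger--Loving \cite{FKiLL} and Field--Kent--Leininger--Loving \cite{FKeLL} proved that
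\begin{equation}\label{E:FKLL}
C_2\,\tau(f)\le \Vol(\overline M_f)\le C_1\,\tau(f),
\end{equation}
where $\tau(f)$ is the translation length on the pants graph, $C_1$ is universal, and $C_2$ depends on a pair of integers called the \emph{capacity} of $f$. The second paper names two further goals: volume estimates for closed manifolds with depth-one foliations and, ultimately, a uniform biLipschitz model. We reach both for strongly irreducible monodromies.

In Section~\ref{S:pants} we use surgery on the junctures of $f$ to produce two $f$-invariant families of disjoint curves, $\nu_+$ and $\nu_-$, which act as end invariants. We join them by an $f$-invariant path in the pants graph, and let $\MM_f$ be the manifold of blocks and tubes defined by this path. The hyperbolic metric on $\overline M_f$ plays no part in the construction.

\begin{theorem}\label{T:torus}
If $f$ is a strongly irreducible end-periodic homeomorphism, then the identification $\MM_f\cong\overline M_f$ is homotopic to a $K$-biLipschitz homeomorphism, where $K$ depends only on the capacity of $f$.
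\end{theorem}

The families $\nu_\pm$ descend to a pants decomposition $P_\partial$ of $\partial\overline M_f$. Suppose a closed manifold $M$ is glued from $\overline M_{f_1},\dots,\overline M_{f_r}$. Each compact leaf $X$ receives a pants decomposition from either side, say $P_X$ and $P_X'$. The model $\MM$ is made from the models $\MM_{f_i}$ by inserting, at each $X$, the blocks and tubes of a hierarchy path from $P_X$ to $P'_X$.

\begin{theorem}\label{T:closed}
Let $M$ be a closed oriented $3$-manifold with a depth-one foliation whose monodromies $f_1,\dots,f_r$ are strongly irreducible. Then the identification of $\MM$ with the hyperbolic manifold $M$ is homotopic to a $K$-biLipschitz homeomorphism, where $K$ depends only on $r$ and the capacities of the $f_i$.
\end{theorem}

There is no hypothesis on the injectivity radius or on the gluing maps.

Lengths and volumes can be read off from the model. Write $[x]_A$ for $x$ if $x\ge A$ and for $0$ otherwise. For a simple closed curve $\gamma\subset S$ put
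\[
h(\gamma)=1+\sum_{\gamma\subset\partial W}[d_W(\nu_+,\nu_-)]_A,\qquad t(\gamma)=d_\gamma(\nu_+,\nu_-).
\]
The sum is over compact non-annular subsurfaces, and $t(\gamma)=0$ if $\gamma\in\nu_\pm$. In the next two theorems, $A$, $\epsilon_0$, and the multiplicative constants in $\asymp$ depend only on the same data as $K$.

\begin{theorem}\label{T:length}
Let $f$ be strongly irreducible. Every primitive closed geodesic in $\overline M_f$ of length less than $\epsilon_0$ is homotopic to a simple closed curve in $S$. The geodesic length $\ell(\gamma)$ of any essential simple closed curve $\gamma\subset S$ satisfies
\[
\min\{\ell(\gamma),1\}\asymp\frac{h(\gamma)}{h(\gamma)^2+t(\gamma)^2}.
\]
\end{theorem}

\begin{theorem}\label{T:volume}
For $M$ as in Theorem~\ref{T:closed},
\[
\Vol(M)\asymp\sum_i\tau(f_i)+\sum_X \dP(P_X,P'_X).
\]
\end{theorem}

\subsection*{Historical notes and future directions}

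Fenley \cite{Fen} compared the hyperbolic metric with one defined by a depth-one foliation, with constants depending on the manifold. Brock--Minsky--Namazi--Souto \cite{BMNS} gave uniform models for manifolds glued from a fixed finite list of pieces, assuming that the gluings have bounded combinatorics and large height. Here there are infinitely many pieces of a given capacity, and neither assumption is available. Huang--Taylor \cite{HT} relate volumes and short geodesics to the curve graph of a surface transverse to a pseudo-Anosov flow.

Whitfield \cite{Whi} took the first step toward an end-periodic model. She showed that a large projection distance between the Handel--Miller laminations forces a short curve in some hyperbolic structure on the mapping torus. She conjectured the same for the totally geodesic structure, and proved it when the boundary components have genus two. The laminations are limits of junctures, so Theorem~\ref{T:length} contains this implication and supplies a converse.

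Several of our tools come from elsewhere. Cutting into maximal cusps follows Agol \cite{Agol} and \cite{FKiLL}, and the surgery in Section~\ref{S:pants} is a variant of Behrstock's projection of markings \cite{Beh}. Lemma~\ref{L:calibration} is a version of the Gromov--Thurston smearing construction \cite[Chapter~6]{Notes}. We rely on a volume inequality of Bridgeman--Brock--Bromberg \cite{BBB}. That a natural map with Jacobian near one is nearly isometric goes back to Besson--Courtois--Gallot \cite{BCG}. It was developed in \cite{BBCG} and applied to model manifolds by Hamenst\"adt--Viaggi \cite{HV}. Our use of geometric limits follows \cite{BCM} and Ohshika--Soma \cite{OS}.

The constant $K$ comes from a compactness argument and is not effective. We do not treat mapping tori that contain essential annuli, where the junctures can be long, or foliations of greater depth.

\subsection*{Comparison with finite-type case}

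For a fibration, the model theorem is applied to the infinite cyclic cover. Our cyclic cover has infinitely generated fundamental group, and compact subsurfaces of $S$ do not have parabolic boundary, so the theory of surface groups does not apply. We therefore drill from $M$ a bounded number of curves. The resulting manifold $M'$ is a union of convex cores of surface groups, glued along thrice-punctured spheres, and \cite{BCM} gives a model for it.

The difficulty is to fill the curves back in. The slopes need not be long, so the usual filling theorems do not apply. For a careless choice of curves, arbitrarily large parts of $M'$ cancel against each other in $M$. For our choice we prove that
\[
\Vol(M')\le\Vol(M)+C.
\]
It is essential that the error is additive. It forces the natural map $M'\to M$ to be a nearly isometric embedding on the thick part, outside a bounded number of balls. We repair the map on those balls by passing to geometric limits.

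\subsection*{Outline of the paper}
Section~\ref{S:prelim} collects the results we use. Section~\ref{S:pants} constructs the model. Section~\ref{S:reps} develops volume inequalities with additive error, and Section~\ref{S:bounding} applies them to $M'$. Theorems~\ref{T:torus} and~\ref{T:closed} are proved in Section~\ref{S:limits}, and Theorems~\ref{T:length} and~\ref{T:volume} in Section~\ref{S:apps}.

\section{Preliminaries}\label{S:prelim}

All manifolds are oriented, and a \emph{curve} is an isotopy class of essential simple closed curves. A constant is \emph{uniform} if it depends only on the number of monodromies and their capacities. In statements about general surfaces or $3$-manifolds, it may depend only on the topology of the surfaces or boundaries involved. The symbols $C$, $O(1)$, and $\asymp$ refer to uniform constants. So does the word ``bounded,'' except in statements about a fixed sequence.

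\subsection{End-periodic homeomorphisms}

We follow \cite[\S2]{FKeLL}. The surface $S$ is connected, has no boundary, and has finitely many ends, all accumulated by genus. A homeomorphism $f$ is \emph{end-periodic} if every end is attracting or repelling for some power of $f$. A \emph{core} is a compact subsurface $Y$ whose complement is a disjoint union of neighborhoods $U_+$ and $U_-$ of the attracting and repelling ends, with $f^{\pm1}U_\pm\subset U_\pm$ and $\bigcap_{i>0} f^{\pm i}U_\pm=\emptyset$. Write $\partial_\pm Y=\partial U_\pm$ and $\UU_\pm=\bigcup_i f^iU_\pm$. The map $f$ is \emph{strongly irreducible} if it has no periodic curves or lines, and no curve can be isotoped into both $\UU_+$ and $\UU_-$. We assume this throughout.

The manifold $N=\overline M_f$ is the quotient of
\[
(S\times\mathbb R)\cup(\UU_+\times\{\infty\})\cup(\UU_-\times\{-\infty\})
\]
by $(x,t)\mapsto(f(x),t-1)$. It is compact, irreducible, atoroidal, and acylindrical, with incompressible boundary \cite{FKiLL}. The \emph{capacity} of $f$ consists of the largest Euler characteristic of a core and the number of curves in a pants decomposition of $\partial N$. Fix a core $Y$ of largest Euler characteristic, and set
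\[
\Delta_\pm=\overline{U_\pm-f^{\pm1}U_\pm},\qquad
\Sigma=Y\cup\Delta_+=fY\cup f\Delta_-,\qquad
J_\pm=\bigcup_{i\in\mathbb Z}f^i\partial_\pm Y .
\]
The \emph{junctures} $J_\pm$ project to a multicurve $J\subset\partial N$. Pushing $\partial_\pm Y$ to level $\pm\infty$ makes $Y$ a properly embedded surface in $N$. Cutting along it gives $\Sigma\times I$, with top $Y\cup\Delta_+$ and bottom $fY\cup f\Delta_-$. We use Lemma~3.1, Proposition~3.4, and Lemma~5.1 of \cite{FKeLL}, in the following forms.
\begin{enumerate}
\item[(E1)] A curve lies in $f^i\Sigma$ for a bounded number of integers $i$.
\item[(E2)] No essential arc of the properly embedded surface $Y$ is homotopic rel endpoints into $\partial N$.
\item[(E3)] The multicurve $J$ extends to a pants decomposition $P_0$ of $\partial N$ of bounded length in the totally geodesic metric.
\end{enumerate}

By a manifold with a \emph{depth-one foliation} we mean a closed connected manifold $M$ obtained from $N_i=\overline M_{f_i}$, $1\le i\le r$, by joining the boundary components in pairs with collars $X\times I$. By Thurston's theorem for Haken manifolds, $M$ is hyperbolic. The double $DN$ of $N$ is an example.

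\subsection{Projections and hierarchy paths}

A \emph{subsurface} is compact, connected, essential, and not a pair of pants. A \emph{family} is a possibly infinite set of disjoint curves. It \emph{cuts} $W$ if its projection $\pi_W$ to the curve graph of $W$ is nonempty \cite{MM}. We write $\mu\approx_W\mu'$ if $d_W(\mu,\mu')$ is bounded. Behrstock's inequality \cite{Beh} says that if $V$ and $W$ overlap and $\mu$ cuts both, then one of $d_V(\partial W,\mu)$ and $d_W(\partial V,\mu)$ is at most a universal constant. By the distance formula \cite{MM}, two pants decompositions have bounded distance $\dP$ in the pants graph if all their non-annular projection distances are bounded.

A \emph{hierarchy path} between pants decompositions $P$ and $P'$ of a compact surface $Z$ is the path of elementary moves obtained by resolving a hierarchy in each component of $Z-(P\cap P')$. It has the following properties; see \cite[\S\S5--6]{MM} and \cite[\S\S5,\,9]{Min}.
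\begin{enumerate}
\item[(H1)] The times at which a curve occurs in the path form an interval.
\item[(H2)] Suppose exactly $n$ moves have $\gamma$ in the boundary of their support. For each sufficiently large $A$, with constants depending also on $A$,
\[1+n\asymp1+\sum_{\gamma\subset\partial W}[d_W(P,P')]_A,\]
the sum being over non-annular $W$.
\item[(H3)] If a move replaces $\beta$ by $\gamma$, then $\beta\approx_\gamma P$. If a move replaces $\gamma$ by $\beta$, then $\beta\approx_\gamma P'$. If $\gamma$ never occurs, then $P\approx_\gamma P'$.
\end{enumerate}

\subsection{Blocks and tubes}

We recall Minsky's construction \cite[\S8]{Min}. The block of a move supported in $W$ is $W\times I$, with a trench dug in one face along the old curve and in the other face along the new curve. Each of the two types of block has a fixed metric. Its boundary consists of standard pairs of pants and flat annuli of a fixed circumference. Given a path, we glue the block that creates a pair of pants to the next block that destroys it. The result embeds in $Z\times\mathbb R$.

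Consider a maximal interval of times during which a curve $\gamma$ occurs, and suppose it begins and ends with a move. It gives a flat boundary torus, which we fill with the unique hyperbolic tube $T$ having this boundary and the meridian prescribed by the embedding. The \emph{height} $h(T)$ is the number of annuli in $\partial T$. The \emph{twisting} $t(T)$ is the distance $d_\gamma$ between the predecessor and the successor of $\gamma$. Let $w(T)$ be the length of the meridian. By \cite[\S\S3.2,\,9]{Min},
\begin{equation}\label{E:tube}
w(T)\asymp h(T)+t(T),\qquad \operatorname{length}(\operatorname{core}T)\asymp h(T)/w(T)^2 .
\end{equation}

If $P$ and $P'$ share no curve, their \emph{maximal cusp} is the hyperbolic structure on $Z\times\mathbb R$ in which $\partial Z$ is parabolic, $P$ is parabolic on one side, and $P'$ on the other. Its convex core is bounded by totally geodesic thrice-punctured spheres. Fix a small Margulis constant $\epsilon$ to define thick and thin parts.

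\begin{theorem}[\cite{BCM}]\label{T:BCM}
For such $P$ and $P'$, the union of the blocks and tubes of a hierarchy path is uniformly biLipschitz homeomorphic, respecting markings, to the convex core of the maximal cusp with its cusps removed. Tubes with $w(T)$ above a uniform constant are carried onto Margulis tubes.
\end{theorem}

The statement in \cite{BCM} includes a standard collar outside each boundary pair of pants, which we have absorbed. We also use two facts about biLipschitz maps.
\begin{enumerate}
\item[(B1)] A meridian-preserving $K$-biLipschitz homeomorphism from the boundary of a model tube to the boundary of a Margulis tube, both of radius at least one, extends to a $K'(K)$-biLipschitz homeomorphism of the tubes \cite[\S8]{BCM}.
\item[(B2)] In dimensions at most three, a homeomorphism can be approximated by locally biLipschitz ones, keeping it fixed on a closed set near which it is already locally biLipschitz. Two $K$-biLipschitz embeddings that are sufficiently close on an open set can be spliced there, with a controlled constant \cite[\S\S3--4]{TV}.
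\end{enumerate}

\subsection{Kleinian groups}

Let $H$ be a geometrically finite hyperbolic structure, without rank-two cusps, on the interior of a compact manifold $E$ with nonempty boundary. Write $C(H)$ for its convex core and $V_C(H)$ for the volume of $C(H)$. A pants decomposition of $\partial E$ is \emph{short} if it contains the parabolic curves and its other curves have bounded length on $\partial C(H)$. One exists by Bers' theorem, and we denote it by $P_H$. For a surface group, its two sides coarsely represent the end invariants.

\begin{enumerate}
\item[(K1)] A thick point in the convex core of a Kleinian surface group is the basepoint of two loops of bounded length that generate a non-abelian group \cite{Can}. A word of length at most two in these loops is then loxodromic.
\item[(K2)] For a Kleinian surface group and a non-annular subsurface $W$, let $g$ be a geodesic joining the projections to $W$ of the end invariants. Fix a large $L$. The projection of the set of curves of length at most $L$ is at bounded Hausdorff distance from $g$. If $g$ is longer than a uniform constant, so is the set of such curves contained in $W$ \cite[Theorem~1.2]{BBCM}.
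\item[(K3)] Let $N$ be acylindrical, with its totally geodesic metric, and let $H$ be a convex cocompact structure on its interior. Then $V_C(H)\ge\Vol(N)+d/C-C$, where $d$ is the Weil--Petersson distance from $\partial N$ to the conformal boundary of $H$ and $C$ depends only on $\partial N$ \cite{BBB}. By \cite{Bro}, we may take $d$ to be the distance between short pants decompositions.
\item[(K4)] In a sequence of finite-volume hyperbolic manifolds, fill a bounded number of cusps along slopes whose normalized lengths tend to infinity. Then the cores become geodesics with lengths tending to zero, and the change in volume tends to zero. On the $\epsilon'$-thick parts, for any $\epsilon'>0$, the inclusions are homotopic to $(1+o(1))$-biLipschitz embeddings. Conversely, drilling a bounded number of geodesics with lengths tending to zero produces such a sequence \cite{HK,BB,FPS}.
\item[(K5)] Let $(Q,\mathcal A)$ be a pared manifold with $\partial Q-\mathcal A$ incompressible. A sequence in $AH(Q,\mathcal A)$ is bounded if each curve in $\partial Q-\mathcal A$ has bounded length along the sequence \cite[Theorem~3.1]{Th3}.
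\end{enumerate}

\section{Cores and pants}\label{S:pants}

\subsection{End invariants from junctures}

\begin{lemma}\label{L:junctures}
A curve that does not cross $J_\pm$ lies in $\UU_\pm$. Conversely, a curve in $\Sigma$ that lies in $\UU_\pm$ does not cross $J_\pm$.
\end{lemma}

\begin{proof}
If $\gamma$ does not cross $J_-$ and lies in no $f^i\overline U_-$, then it lies in $f^iY$ for all large $i$, contrary to (E1). The other sign is symmetric.

Suppose $\gamma\subset\Sigma$ lies in $\UU_+$ and crosses $f^i\partial_+Y$. Since $\Sigma$ misses $fU_+$, we have $i\le0$, so $\gamma$ misses $f^iU_-\subset U_-$. Hence $\gamma$ contains an essential arc of $f^iY$ with both endpoints on $f^i\partial_+Y$. This arc lies in $\UU_+$ and so flows into $\partial N$, contrary to (E2). For the other sign, $i\ge1$ and $\gamma$ misses $f^iU_+$.
\end{proof}

Let $Z\subset S$ be a compact essential surface, possibly disconnected. Let $\alpha$ be a family that cuts no component of $Z$. Let $\mu$ be a family such that every non-peripheral curve of $Z$ crosses $\mu$ or belongs to it. Fix a large universal constant $B$. Define $L$ to be the set of non-peripheral curves of $Z$ that either belong to $\mu$, or lie in the boundary of a non-annular $W\subset S$ that is cut by both families and has $d_W(\alpha,\mu)\ge B$.

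We show below that $L$ is a multicurve. Starting from $L$, as long as some complementary component $Z'$ is not a pair of pants, add a curve of $\pi_{Z'}(\mu)$. Call the resulting pants decomposition $\Pi(Z;\alpha,\mu)$.

\begin{lemma}\label{L:surgery}
The curves of $L$ are disjoint. Moreover, $\Pi(Z;\alpha,\mu)\approx_V\mu$ for every subsurface $V\subset Z$ cut by both.
\end{lemma}

\begin{proof}
Suppose $\gamma\in L$ bounds $W$ as in the definition. A curve $\beta\subset Z$ is disjoint from $\alpha$. So if $\beta$ cuts $W$, then $d_W(\beta,\mu)$ is large. In particular no curve of $\mu$ in $Z$ crosses $\gamma$. If another curve $\gamma'\in L$, bounding $W'$, crossed $\gamma$, then both $d_W(\gamma',\mu)$ and $d_{W'}(\gamma,\mu)$ would be large. This contradicts Behrstock's inequality, so $L$ is a multicurve.

Suppose this $\gamma$ cuts $V$. Since $\alpha$ cuts $W$, we have $W\not\subset V$, so $\partial V$ cuts $W$. Then $d_W(\partial V,\mu)$ is large, and $\gamma\approx_V\mu$ by Behrstock's inequality. The same conclusion is trivial for $\gamma\in\mu$. If $L$ does not cut $V$, let $\beta\in\pi_{Z'}(\mu)$ be the first added curve that does. Then $V\subset Z'$, and $\beta$ meets each arc of $\mu\cap Z'$ at most four times. Hence $\beta\approx_V\mu$.
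\end{proof}

By Lemma~\ref{L:junctures} and strong irreducibility, every curve in $\UU_\pm$ crosses $J_\mp$. We may therefore define $f$-invariant pants decompositions of $\UU_\pm$ by
\[
\nu_\pm=J_\pm\cup\bigcup_{i\in\mathbb Z}f^i\,\Pi(\Delta_\pm;J_\pm,J_\mp).
\]
They descend to a pants decomposition $P_\partial$ of $\partial N$. By Lemma~\ref{L:junctures} again, every curve of $S$ crosses or belongs to $\nu_+$, and likewise for $\nu_-$. So we may define a pants decomposition of $S$ by
\[
P=(\nu_+\cap\overline U_+)\ \cup\ \Pi(Y;\partial_+Y,\nu_-)\ \cup\ (\nu_-\cap\overline U_-).
\]
For a subsurface $W$, let $i(W)$ be the largest $i$ for which the curves of $\nu_+$ in $f^i\overline U_+$ cut $W$, and let $i(W)=-\infty$ if there is none.

\begin{lemma}\label{L:switch}
If $i\le i(W)$, then $f^iP\approx_W\nu_+$. If $i>i(W)$, then $f^iP\approx_W\nu_-$, provided both cut $W$.
\end{lemma}

\begin{proof}
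In the first case a common curve of $f^iP$ and $\nu_+$ cuts $W$. In the second, either a common curve of $f^iP$ and $\nu_-$ cuts $W$, or $W\subset f^iY$ and Lemma~\ref{L:surgery} applies.
\end{proof}

\subsection{The model}

The decompositions $P$ and $fP$ agree outside $\Sigma$. Join them by a hierarchy path in $\Sigma$. Its translates concatenate to a bi-infinite path, whose $i$th \emph{segment} runs from $f^iP$ to $f^{i+1}P$. Place its blocks in $S\times\mathbb R$, with $f^iP$ at level $-i$, and project them to $N$. A curve may occur in several maximal intervals of this path. The curves with an interval infinite to the past are those of $\nu_+$, and the curves with an interval infinite to the future are those of $\nu_-$. These intervals leave trenches along $P_\partial$.

For a closed manifold $M$, do this in every $N_i$. In each collar $X\times I$, insert the blocks of a hierarchy path between the decompositions $P_X$ and $P'_X$ given by $P_\partial$ on its two sides. The complement in $M$ of all the blocks is a union of solid tori. Filling these with hyperbolic tubes defines $\MM$. For $M=DN$ we make the same choices on both sides, so that $\MM$ has a reflection, and we define $\MM_f$ to be one half of it. Our theorems hold for all choices made in the construction.

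The \emph{cutting pants} are the pairs of pants of $P$ in $Y$ and those of $P_\partial$, for each $N_i$. The tubes adjacent to them are the \emph{cutting tubes}. There are boundedly many of each. Let $M'$ be the complement in $M$ of the cores of the cutting tubes.

The cutting pants divide $M'$ into products, one for each component of $\Sigma-(P\cap fP)$ or $X-(P_X\cap P_X')$ other than a pair of pants. Each product is the convex core of a maximal cusp. Thrice-punctured spheres are rigid, so these cores glue up to a complete finite-volume hyperbolic metric on $M'$. Let $N'$ be the part of $M'$ coming from $N$, and $X'$ the part coming from $X\times I$. We apply Theorem~\ref{T:BCM} to each product, and use (B2) to match the maps in collars of the cutting pants. This gives the following.

\begin{proposition}\label{P:drilled}
The complement of the cutting tubes in $\MM$ is uniformly biLipschitz homeomorphic to the complement of the cusps in $M'$, in the natural homotopy class. The other tubes with $w(T)$ above a uniform constant are carried onto Margulis tubes. \qed
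\end{proposition}

\subsection{The tubes}

We need to know that two large tubes never become parallel when the cutting tubes are filled. This is the reason for including $L$ in the surgery.

\begin{proposition}\label{P:tubes}
There are uniform constants $A$ and $D$ such that the following hold for every curve $\gamma\subset S$.
\begin{enumerate}
\item Every interval of $\gamma$ after the first is finite, and its tube has $w\le D$.
\item The first interval has height $\asymp h(\gamma)$. If it is finite, its twisting is $t(\gamma)+O(1)$. If $\gamma$ never occurs, then $h(\gamma)$ and $t(\gamma)$ are bounded.
\item If $\gamma$ lies in $\UU_+$ or $\UU_-$, then the tube of every finite interval has $w\le D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W$ be non-annular. By Lemma~\ref{L:switch}, $d_W(f^iP,f^{i+1}P)$ is bounded unless $i=i(W)$, in which case it is $d_W(\nu_+,\nu_-)+O(1)$. By (E1), only boundedly many segments have blocks adjacent to $\gamma$. So (H2) shows that, for large $A$, one plus the total height of the intervals of $\gamma$ is $\asymp h(\gamma)$.

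(1) Let $I$ be an interval of $\gamma$ other than the first. After translating by $f$, assume that an earlier interval ends in segment $-1$. By (H1), $\gamma\notin P$ and $I$ begins in a segment $a\ge0$. Thus $\gamma\subset f^{-1}\Sigma\cap f^a\Sigma\subset Y$. Since $\gamma\notin P$, it is non-peripheral in $Y$ and is not in the set $L$ used for $Y$. In particular $\gamma\notin\nu_-$, so $I$ is finite.

If $\gamma\subset\partial W$ and $i(W)\ge0$, then $\partial_+Y$ cuts $W$. Since $\gamma\notin L$, it follows that $d_W(\nu_+,\nu_-)$ is bounded. So $I$ has bounded height by (H2). For the annulus about $\gamma$ we have $i(\gamma)<0$, so (H3) and Lemma~\ref{L:switch} bound the twisting. Now apply \eqref{E:tube}.

(2) The height estimate follows from (1) and the first paragraph. Suppose the first interval begins in segment $a$ and ends in segment $b$. By (H3) its twisting is $d_\gamma(f^aP,f^{b+1}P)+O(1)$. Since $\gamma\subset f^b\Sigma$, we have $b+1>i(\gamma)$. If $a\le i(\gamma)$, we are done by Lemma~\ref{L:switch}. Otherwise $\gamma$ does not occur in segment $i(\gamma)$. Then $t(\gamma)$ is bounded by (H3), and so is the twisting. The same argument bounds $t(\gamma)$ if $\gamma$ never occurs.

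(3) For $\gamma\in\nu_\pm$ this follows from (1). Any other such curve that occurs in the path is, by Lemma~\ref{L:junctures}, a translate of a non-peripheral curve of $\Delta_\pm$. So assume $\gamma\subset\Delta_\pm$ and $\gamma\notin\nu_\pm$. Let $W$ be the annulus about $\gamma$ or a subsurface with $\gamma\subset\partial W$. If $W\subset\Delta_\pm$, then $d_W(\nu_+,\nu_-)$ is bounded by Lemma~\ref{L:surgery}. If not, then $J_\pm$ cuts $W$, and the distance is bounded because $\gamma\notin L$. Thus $h(\gamma)$ and $t(\gamma)$ are bounded, and (1) and (2) apply.
\end{proof}

\begin{proposition}\label{P:hyperbolic}
If $\Gamma$ is any set of tubes of $\MM$ with $w>D$, then $M-\Gamma$ is hyperbolic.
\end{proposition}

\begin{proof}
The cores of the tubes are essential in $M$, so $M-\Gamma$ is irreducible. By Thurston's theorem it suffices to show that every incompressible torus in it is peripheral.

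Push each tube of $\Gamma$ that meets a collar $X\times I$ into that collar. By Proposition~\ref{P:tubes}(3), no tube that remains in $N_i$ is homotopic into $\partial N_i$. An incompressible annulus in $N_i$ is parallel into $\partial N_i$. If it misses $\Gamma$, then the solid torus it cuts off contains no tube of $\Gamma$. Hence our torus can be isotoped into a collar or into some $N_i$.

In the second case it lifts to $S\times\mathbb R$. Indeed, either it can be isotoped off a fiber that misses the cores, or it meets that fiber in an essential curve. In the latter event its fundamental group has cyclic image in $\pi_1N_i$, and this image meets $\pi_1S$ nontrivially, so lies in $\pi_1 S$.

In both cases we have a torus in the complement of level curves in a product. These curves are pairwise non-homotopic, by (H1) in the collar and by Proposition~\ref{P:tubes}(1) in $S\times\mathbb R$. Choose level surfaces separating the curves from one another, and minimize their intersection with the torus. If the intersection were nonempty, a highest and a lowest annulus of the torus would each enclose a level curve homotopic to its core. This would give two homotopic level curves. So the torus lies in a product with a single level curve removed, where it is peripheral.
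\end{proof}

\section{Volumes of representations}\label{S:reps}

\subsection{Volume relative to a pants decomposition}

Give the signed measures on $S^2=\partial\HH$ the total variation norm, and extend the signed volume $\operatorname{vol}$ of an ideal tetrahedron multilinearly to measures. For $a,b,c$ of mass zero and $m$ of mass one, put $\Omega(a,b,c)=6\operatorname{vol}(m,a,b,c)$. By the cocycle identity this is independent of $m$. Thus $\Omega$ is a bounded, closed, $\PSL$-invariant $3$-form on $\Prob(S^2)$. Its integral over the affine simplex spanned by four Dirac masses is the signed volume of the corresponding tetrahedron.

The maps into $\Prob(S^2)$ used below are smooth, or are Lipschitz with locally finite-dimensional image. For two such maps, the straight-line homotopy gives
\begin{equation}\label{E:homotopy}
\psi^*\Omega-\psi'^*\Omega=d\beta,\qquad|\beta|\le C(|d\psi|+|d\psi'|)^2 .
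\end{equation}

Let $E$ be a compact $3$-manifold, $R$ a pants decomposition of $\partial E$, and $\rho\colon\pi_1E\to\PSL$ any representation. Call a $\rho$-equivariant map $\psi\colon\widetilde E\to\Prob(S^2)$ \emph{adapted} to $R$ if it has the following two properties. On each lifted collar of a curve of $R$ it is a constant Dirac mass. Each complementary pair of pants is cut into two hexagons, and each lifted hexagon is mapped in a standard way to the affine triangle spanned by the three adjacent masses. Set
\[
V_\rho(E,R)=\int_E\psi^*\Omega,\qquad V^*(E,R)=\sup_\rho V_\rho(E,R).
\]

By \eqref{E:homotopy} and Stokes' theorem, $V_\rho(E,R)$ changes by $O(1)$ if we change the adapted map or change $R$ by an elementary move. It is additive up to $O(1)$ under gluing along collars and pairs of pants. Taking $\psi$ simplicial expresses it as a sum of volumes of straight tetrahedra. Hence, if $\rho$ is the holonomy of a closed manifold, or of a maximal cusp with parabolic curves $R$, then $V_\rho$ is the volume of the manifold or of its convex core.

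\begin{lemma}\label{L:calibration}
Let $H$ be a geometrically finite structure on $E$ as in Section~\ref{S:prelim}, and let $\rho$ be any representation of $\pi_1E$. There is a measurable function $u\colon H\to[-1,1]$ such that
\[
V_\rho(E_1,P_{H_1})=\int_{C(H_1)}u+O(1)
\]
for every geometrically finite cover $H_1$ of $H$ with compact core $E_1$. The error depends only on $\partial E_1$. If $\rho$ is the holonomy of $H$, we may take $u=1$. In particular,
\[V^*(E,P_H)=V_C(H)+O(1).\]
\end{lemma}

\begin{proof}
The limit set of $H$ has measure zero. So there is a measurable $\rho$-equivariant map $\phi\colon S^2\to S^2$, defined almost everywhere, which we may prescribe freely on a fundamental domain. If $\rho$ is the holonomy, take the identity. Let $\lambda_x$ be the visual probability measure at $x\in\HH$, and put $\psi(x)=\phi_*\lambda_x$. This map is equivariant and $2$-Lipschitz.

Tile $\HH$ by regular ideal tetrahedra, of volume $v_3$, and let $\Lambda<\PSL$ be the symmetry group of the tiling. On each tetrahedron, take barycentric coordinates in the Klein model centered at its barycenter. They define a $\Lambda$-equivariant Lipschitz map $s\colon\HH\to\Prob(S^2)$, which sends each tetrahedron onto the affine simplex on its vertices. We have $s^*\Omega=\theta\,d\!\operatorname{vol}$, where $\theta\ge0$ is $\Lambda$-invariant and has mean one.

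For $g\in\PSL/\Lambda$, put $\psi_g=\phi_*\circ g\circ s\circ g^{-1}$. No tetrahedron has volume greater than $v_3$, so $|\psi_g^*\Omega|\le\theta\circ g^{-1}$. Now average \eqref{E:homotopy}, for the maps $\psi$ and $\psi_g$, over the Haar probability measure on $\PSL/\Lambda$. We obtain
\[
\psi^*\Omega=u\,d\!\operatorname{vol}+d\beta,\qquad|u|\le1,\quad|\beta|\le C,
\]
with $u$ and $\beta$ invariant under $\pi_1E$. If $\phi$ is the identity, then $u=1$.

Truncate $C(H_1)$ far out in its cusps. The result is a copy of $E_1$ whose boundary has bounded area. Since $P_{H_1}$ is short, there is an adapted map that is uniformly Lipschitz on this boundary; it is constant on the thin parts and on the truncating annuli. Stokes' theorem and \eqref{E:homotopy} complete the proof.
\end{proof}

\subsection{Overlaps}

\begin{lemma}\label{L:isoperimetric}
Let $H$ be as above. Let $e\colon H\to\mathbb Z_{\ge0}$ be integrable, with bounded total variation. Suppose that $e$ vanishes at all thick points outside a bounded neighborhood of a $\pi_1$-injective pleated surface of bounded area. Then $\int e\le C$.
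\end{lemma}

\begin{proof}
A thick point near the pleated surface is near a point where the surface has definite injectivity radius. So the support of $e$ meets the thick part in a set of bounded volume. By the coarea formula, it suffices to show that each superlevel set $O$ of $e$ satisfies $\Vol(O)\le Ca$, where $a$ is the area of $\partial O$.

First consider the thick part of $O$. If $a$ exceeds a small constant, the estimate follows from the volume bound. If $a$ is small, the relative isoperimetric inequality shows that each thick $\epsilon$-ball is almost contained in $O$ or almost disjoint from it. The thick part is connected and has infinite volume, so all the balls are of the second kind. Summing that inequality over a cover by balls gives the estimate.

In a thin part, the outward unit radial field has divergence at least $2$. Cut it off in a collar of the thin part and integrate over $O$. This bounds the thin volume of $O$ by a constant times the sum of $a$ and its thick volume.
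\end{proof}

Now cut $\partial E$ along some of its parabolic curves, and let $Z$ be a $\pi_1$-injective union of the resulting components. Let $H_Z$ be the disjoint union of the corresponding covers of $H$. The outer side of $C(H_Z)$ projects isometrically into $\partial C(H)$. Let $P^{\rm in}$ be obtained from $P_H$ by replacing its part in $Z$ with a short pants decomposition of the inner side of $C(H_Z)$.

\begin{proposition}\label{P:inward}
Let $\rho$ be the holonomy of $H$. If no loxodromic element stabilizes two distinct lifts of components of $Z$, then
\[
V^*(E,P^{\rm in})=V_C(H)-V_C(H_Z)+O(1)=V_\rho(E,P^{\rm in})+O(1).
\]
\end{proposition}

\begin{proof}
Let $m$ be the multiplicity function of the immersion $C(H_Z)\to C(H)$. By additivity and Lemma~\ref{L:calibration}, for every representation $\rho'$,
\[
V_{\rho'}(E,P^{\rm in})=\int_{C(H)}(1-m)u+O(1).
\]
For $\rho'=\rho$ this is the second equality. In general the integral is at most $\int_{C(H)}(1-m)+2\int(m-1)_+$, so it remains to bound $\int(m-1)_+$.

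The convex hulls of the limit sets of the lifts of $Z$ form a locally finite collection in $\HH$, and $m$ counts the hulls containing a point. Suppose $x$ projects to a thick point, lies in two hulls, and is far from the boundary of every hull. By (K1), the first lift is stabilized by a loxodromic element $g$ that moves $x$ a bounded distance. The points $x$ and $gx$ lie in the same finite set of hulls, so $g$ permutes these hulls. A power of $g$ then stabilizes two lifts, contrary to hypothesis.

So $(m-1)_+$ vanishes at thick points far from the image of $\partial C(H_Z)$. Its total variation is at most the area of that surface, and Lemma~\ref{L:isoperimetric} applies.
\end{proof}

The next estimate requires no bound on the lengths of the pants curves.

\begin{proposition}\label{P:pleated}
Let $H$ be a quasi-Fuchsian structure on $X\times I$, with $X$ closed, and let $\rho$ be its holonomy. Then $V_\rho(X\times I,R)\le V_C(H)+C$ for every pants decomposition $R$ of the boundary.
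\end{proposition}

\begin{proof}
Straightening the triangles of an adapted map gives two pleated surfaces $X_0$ and $X_1$ in $C(H)$, which realize the two sides of $R$. Let $e_j(x)$ be the algebraic intersection number of $X_j$ with a ray from $x$ to the top end. Then $V_\rho(X\times I,R)=\int(e_1-e_0)+O(1)$. Indeed, $e_1-e_0$ and the signed multiplicity of the straight tetrahedra are integrable functions with the same distributional derivative. Outside $C(H)$ we have $e_0=e_1\in\{0,1\}$. So it suffices to bound $\int(e_j-1)_+$ and $\int(-e_j)_+$. By Lemma~\ref{L:isoperimetric}, we need only show that $e_j(x)\in\{0,1\}$ when $x\in C(H)$ is thick and far from $X_j$.

By (K1), $x$ lies on a connected graph that misses $X_j$ and carries a non-abelian subgroup. Gabai proved that the singular and embedded Thurston norms agree \cite[Corollary~6.18]{Gab}. Hence, in the complement of the graph, $X_j$ is homologous to an embedded surface of Thurston norm at most $|\chi(X)|$. We may use this surface to compute $e_j(x)$.

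A component that is homologically nontrivial in $H$ has genus at least that of $X$. So there is exactly one such component, and it contributes $0$ or $1$. The other components are spheres and tori. They bound compact regions whose fundamental groups have cyclic image in $\pi_1H$. These regions cannot contain the graph, so they contribute nothing.
\end{proof}

\section{Bounding volume}\label{S:bounding}

By (E3), (K3), and Lemma~\ref{L:calibration}, every pants decomposition $R$ of $\partial N$ satisfies
\begin{equation}\label{E:BBB}
V^*(N,P_0)\le\Vol(N)+C,\qquad V^*(N,R)\ge\Vol(N)+\frac{\dP(R,P_0)}{C}-C .
\end{equation}
For the second inequality, choose a convex cocompact structure in which $R$ is short.

\subsection{One mapping torus}

Let $H$ be the structure on $N$ in which $J$ is parabolic and the convex core has totally geodesic boundary. The double of $C(H)$ is $DN-J$. This is a Dehn filling of $DN-P_0$, which is the double of the convex core of a maximal cusp. Filling does not increase volume, so
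\begin{equation}\label{E:HJ}
V_C(H)\le V^*(N,P_0)+C\le\Vol(N)+C .
\end{equation}

Every compact subsurface of $S$ bounded by junctures now defines a Kleinian surface group. Let $H_Y$ and $H_\Sigma$ be the covers of $H$ corresponding to the components of $Y$ and $\Sigma$. Define a pants decomposition $R$ of $S$ as follows. On $\overline U_\pm$ it is the lift of $P_H$. On $Y$ it is a short pants decomposition of the \emph{bottom} of $C(H_Y)$.

Recall that $N$ cut along $Y$ is $\Sigma\times I$. The top of $C(H_\Sigma)$ therefore consists of the totally geodesic surface $\Delta_+$ and the top of $C(H_Y)$. The bottom consists of $f\Delta_-$ and the bottom of the convex core for $fY$. So $fR$ is short on the bottom of $C(H_\Sigma)$.

\begin{lemma}\label{L:identify}
In each of $\Delta_+$, $\Delta_-$, and $Y$, the decompositions $R$ and $P$ are at bounded distance in the pants graph.
\end{lemma}

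\begin{proof}
We show that $R\approx_WP$ for every non-annular subsurface $W$ of one of these surfaces.

Let $W\subset\Delta_+$. By (E1) and strong irreducibility, $f^i\partial_-Y$ cuts $W$ for some bounded $i\ge1$. Apply (K2) to the component of $S-(U_-\cup f^iU_+)$ containing $W$, which has bounded topology. Since $\Delta_+$ is totally geodesic, the curves of bounded length contained in $W$ form a set of bounded diameter. So the geodesic in (K2) has bounded length, and all curves of bounded length have nearby projections to $W$. This applies to the curves of $R$ in $\Delta_+$ and to the parabolic curves $f^i\partial_-Y$. With Lemma~\ref{L:surgery}, it gives $R\approx_WJ_-\approx_WP$. The case $W\subset\Delta_-$ is symmetric.

Now let $W\subset Y$. We claim that $R\approx_WfR$. The top invariants of $H_Y$ and $H_\Sigma$ have a common projection $a$ to $W$. Their bottom invariants project to $b=\pi_W(R)$ and $b'=\pi_W(fR)$. By (K2) for $\Sigma$, the point $b$ is near $[a,b']$, which proves the claim if $d_W(a,b')$ is bounded. Otherwise there is a curve of bounded length in $W$ near $b'$. By (K2) for $Y$, the point $b'$ is then near $[a,b]$, and the claim again follows.

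If $W\not\subset fY$, then either $f\partial_-Y$ cuts $W$ or $W\subset f\Delta_-$. In both cases $fR\approx_W\nu_-$. If $W\subset fY$, then $d_W(fR,\nu_-)=d_{f^{-1}W}(R,\nu_-)$, and we repeat the argument with $f^{-1}W\subset Y$. By (E1) this stops after a bounded number of steps. Hence $R\approx_W\nu_-\approx_WP$.
\end{proof}

\begin{proposition}\label{P:one}
We have $\Vol(N')=\Vol(N)+O(1)$ and $\dP(P_\partial,P_0)\le C$.
\end{proposition}

\begin{proof}
Write $(P,fP)$ for the pants decomposition of $\partial(\Sigma\times I)$ consisting of $P$ on top, $fP$ on the bottom, and $\partial\Sigma$. All parabolic elements of $\PSL$ are conjugate. So the maximal cusps that make up $N'$ can be amalgamated to representations of the components of $\Sigma$, and $\Vol(N')\le V^*(\Sigma\times I,(P,fP))+C$. By Lemma~\ref{L:identify} we may replace $(P,fP)$ by $(R,fR)$.

Apply Proposition~\ref{P:inward} to $H_\Sigma$, with $Z$ the copy of $Y$ on top. Two lifts of $Y$ share only peripheral elements, which are parabolic, and $P^{\rm in}=(R,fR)$. Let $\rho$ be the holonomy of $H$. Then
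\[
\Vol(N')\le V_\rho(\Sigma\times I,(R,fR))+C\le V_\rho(N,P_H)+C\le V_C(H)+C,
\]
where the middle step glues $Y$ to $fY$. By \eqref{E:HJ}, $\Vol(N')\le\Vol(N)+C$. Conversely, $DN$ is a filling of the double of $N'$, so $\Vol(N)\le\Vol(N')$.

Finally, Lemmas~\ref{L:identify} and~\ref{L:calibration} give $V^*(N,P_\partial)=V_C(H)+O(1)$. Now \eqref{E:HJ} and \eqref{E:BBB} bound $\dP(P_\partial,P_0)$.
\end{proof}

\subsection{Closed manifolds}

\begin{theorem}\label{T:gap}
There is a uniform $\Theta$ such that $0\le\Vol(M')-\Vol(M)\le\Theta$.
\end{theorem}

\begin{proof}
Let $\rho$ be the holonomy of $M$. For $N=N_i$, let $H$ now denote the cover of $M$ corresponding to $N$. It is convex cocompact by the covering theorem \cite{Can}, and the covers $H_X$ of the compact leaves are quasi-Fuchsian. Since $N$ is acylindrical, Proposition~\ref{P:inward} applies with $Z=\partial N$. Write $P_i^{\rm in}$ for the resulting decomposition.

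Decompose $N$ into a smaller copy of itself and a collar, with $P_0$ on the interface and $P_H$ on the outside. Lemma~\ref{L:calibration} and Proposition~\ref{P:pleated} give
\[
V_C(H)\le V_\rho(N,P_0)+V_C(H_{\partial N})+C .
\]
Combining this with Proposition~\ref{P:inward}, we obtain $V^*(N,P_i^{\rm in})\le V^*(N,P_0)+C$. By \eqref{E:BBB}, $P_i^{\rm in}$ is at bounded distance from $P_0$. By Proposition~\ref{P:one}, it is at bounded distance from $P_\partial$. The same three results give
\[
V_\rho(N_i,P_i^{\rm in})\ge V^*(N_i,P_i^{\rm in})-C\ge\Vol(N_i)-C\ge\Vol(N'_i)-C .
\]

The decompositions $P^{\rm in}_i$ on the two sides of a collar $X\times I$ together form $P_{H_X}$. We have just seen that this is at bounded distance from $(P_X,P_X')$. By Lemma~\ref{L:calibration},
\[
V_\rho(X\times I,P_{H_X})\ge V^*(X\times I,(P_X,P'_X))-C\ge\Vol(X')-C .
\]
Summing over the pieces and the collars gives $\Vol(M)\ge\Vol(M')-C$. The other inequality holds because $M$ is a filling of $M'$.
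\end{proof}

\section{Natural maps and geometric limits}\label{S:limits}

\subsection{Natural maps}

\begin{lemma}\label{L:natural}
Given $\epsilon',\delta>0$ there is a constant $c$ with the following property. Let $H$ be a hyperbolic Dehn filling of a finite-volume hyperbolic manifold $H'$, whose cores are essential in $H$. Then the inclusion is homotopic to a smooth map $F\colon H'\to H$, and there are at most $c\,(\Vol H'-\Vol H)$ \emph{exceptional} unit balls in $H'$, such that on the rest of the $\epsilon'$-thick part:
\begin{enumerate}
\item $F$ is injective and preserves orientation;
\item $dF$ is $(1+\delta)$-biLipschitz, and $F$ has universally bounded second derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho\colon\pi_1H'\to\pi_1H$ be induced by inclusion, and let $\phi\colon S^2\to S^2$ be its measurable equivariant Furstenberg map. By double ergodicity, the measures $\mu_x=\phi_*\lambda_x$ have no atoms. Let $F(x)$ be the barycenter of $\mu_x$, as in \cite{BCG,FK}. Let $q$ be the second moment of $\mu_x$, viewed as a measure on the unit tangent sphere at $F(x)$. It has trace one. The inequalities of \cite{BCG} read
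\[
|\langle(1-q)\,dF(v),v'\rangle|\le\tfrac2{\sqrt3}\,|v|\,\langle qv',v'\rangle^{1/2},\qquad
|\Jac F|^2\le\frac{64}{27}\,\frac{\det q}{\det(1-q)^2}\le1 .
\]

We first check that $F$ has degree one. Let $x$ tend to a cusp, and let $g$ be an element of the cusp group with $\rho(g)\ne1$. Then $\|\rho(g)_*\mu_x-\mu_x\|\to0$. Conjugate so that $F(x)$ is the origin, and pass to a limit $\mu$ of the $\mu_x$. This limit has mean zero, so it is not a Dirac mass. The conjugates of $\rho(g)$ have fixed trace, so if they diverged, or converged to a parabolic, then $\mu$ would be a Dirac mass. Hence they converge to the identity, or to a loxodromic whose axis contains the origin.

Thus $F$ sends deep cusp tori close to closed geodesics or deep into cusps. It extends over the filling tori inside these neighborhoods, so almost every point of $H$ has signed preimage count one. Put $\eta=\Vol H'-\Vol H$. By the area formula,
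\begin{equation}\label{E:defect}
\int_{H'}(1-\Jac F)=\eta,\qquad\int_H(\#F^{-1}(y)-1)\,dy\le\eta .
\end{equation}

The function $\det q/\det(1-q)^2$ attains its maximum $27/64$ only when $q$ is scalar, and its upper limit at degenerate $q$ is at most $1/4$. So wherever $\Jac F\ge1-\delta'$, with $\delta'$ small, $q$ is nearly scalar and $dF$ is $(1+\delta)$-biLipschitz. By the implicit function theorem, $F$ has universal $C^2$ bounds on a definite ball about such a point. It follows that if $\Jac F<1-\delta'$ at a point, then $1-\Jac F$ has definite integral over a small ball about that point. By \eqref{E:defect}, the $\epsilon'$-thick points near such a point are covered by a constant times $\eta$ unit balls.

If two of the remaining thick points have the same image, then $F$ is at least two-to-one over the image of a definite ball about each. By \eqref{E:defect} again, such points are covered by a constant times $\eta$ further unit balls.
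\end{proof}

\subsection{Limits of models}

Fix a sequence $M_n$ with $r$ and the capacities bounded, and let $\MM_n$ be the models. Limits, boundedness, and the phrase ``for large $n$'' refer to a fixed non-principal ultrafilter. A sequence of tubes is \emph{long} if $w\to\infty$, and \emph{tall} if $h\to\infty$. Tall tubes are long.

Let $\Gamma$ be a finite set of long tubes. For large $n$, $M_n-\Gamma$ is hyperbolic by Proposition~\ref{P:hyperbolic}. In $M_n'$, each tube of $\Gamma$ is a cusp or is a Margulis tube whose core length tends to zero. So (K4) and Theorem~\ref{T:gap} give
\begin{equation}\label{E:sandwich}
\Vol(M_n)\le\Vol(M_n-\Gamma)\le\Vol(M_n'-\Gamma)\le\Vol(M_n)+\Theta+o(1).
\end{equation}
By Proposition~\ref{P:drilled} and (K4), the union of the blocks has a uniformly biLipschitz copy in a uniformly thick part of $M'_n-\Gamma$. The natural map $M_n'-\Gamma\to M_n-\Gamma$ has at most $b$ exceptional balls, where $b$ \emph{does not depend on $\Gamma$}.

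Choose a base block in each $\MM_n$. The unions of the blocks have a connected pointed limit. Fill those of its boundary tori whose tubes are not long, and call the result $\GG$. The boundary of $\GG$ consists of open annuli, coming from tall tubes, and tori, coming from the other long tubes. Each compact subset of $\GG$ is identified with a subset of $\MM_n$ for large $n$.

\begin{lemma}\label{L:exhaust}
The manifold $\GG$ is exhausted by compact connected submanifolds $Q$ such that each component of the frontier of $Q$ has negative Euler characteristic, has its boundary on tall tubes, and is $\pi_1$-injective in $M_n$. If $\Gamma$ contains all the long tubes adjacent to $Q$, then $\pi_1Q$ injects into $\pi_1(M_n-\Gamma)$.
\end{lemma}

\begin{proof}
Consider one of the products $\Sigma\times I$ or $X\times I$ and one time in its path. The pairs of pants present at that time form a level surface, once we join them by annuli running just below the tubes. Cut this surface along the tall tubes, and call the components \emph{sheets}. Keep one copy of each sheet. Since they are stacked in order of time, the sheets can be made disjoint. Each is isotopic to an essential part of a leaf, and so is $\pi_1$-injective.

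A sheet has boundedly many pairs of pants, joined across tubes of bounded height. So the sheets in $\GG$ are compact and form a locally finite collection. Each region between adjacent sheets is a thickened union of sheets containing a single block. Discard the finitely many sheets that contain a cutting pair of pants or touch a cutting tube that is not tall. The remaining sheets have boundary on tall tubes and cut $\GG$ into compact pieces. Take $Q$ to be a finite connected union of these pieces. The last assertion holds because the frontier of $Q$ is then a properly embedded incompressible surface in $M_n-\Gamma$.
\end{proof}

From now on $Q$ denotes such a submanifold. It is pared by $Q\cap\partial\GG$, being a piece of the hyperbolic manifold $M_n-\Gamma$ cut along an essential surface. In the next two statements, all sets of tubes are finite sets of long tubes adjacent to $\GG$.

\begin{lemma}\label{L:bounded}
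Given $Q$ and $\Gamma_0$, there is $\Gamma\supset\Gamma_0$ such that the holonomies of $M_n-\Gamma$ are faithful on $\pi_1Q$ and, after conjugation, bounded on it.
\end{lemma}

\begin{proof}
If $\GG$ is compact, this is Mostow rigidity. Otherwise choose $Q\subset Q_0\subset\dots\subset Q_b$ whose frontiers are far from one another in the union of the blocks. Let $\Gamma$ consist of $\Gamma_0$ and the long tubes adjacent to $Q_b$. Each exceptional ball of the natural map $M_n'-\Gamma\to M_n-\Gamma$ meets at most one of the frontiers. So this map is uniformly Lipschitz on the frontier of some $Q_j$. By (K5) the holonomies are bounded on $\pi_1Q_j$, and hence on $\pi_1Q$.
\end{proof}

\begin{proposition}\label{P:limit}
After conjugation, the holonomies of $M_n$ converge on $\pi_1\GG$ to an injection $\pi_1\GG\to\pi_1M_\infty$, where $M_\infty$ is a geometric limit of the $M_n$. Loops in $\partial\GG$ become parabolic.
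\end{proposition}

\begin{proof}
We claim that every $\Gamma_0$ lies in a set $\Gamma_1$ whose meridians have normalized lengths tending to infinity in $M_n-\Gamma_1$. Given the claim, (K4) shows that drilling any $\Gamma$ from $M_n$ changes neither the geometric limit nor the limit of the holonomies. The proposition then follows from Lemma~\ref{L:bounded}, since a limit of discrete faithful representations of a non-elementary group is faithful.

By \eqref{E:sandwich}, the function $v(\Gamma)=\lim(\Vol(M_n-\Gamma)-\Vol(M_n))$ is bounded. It is also increasing. Choose $\Gamma_1\supset\Gamma_0$ with $v(\Gamma_1)$ so close to the supremum that, for every $\Gamma\supset\Gamma_1$, the natural map $M_n-\Gamma\to M_n-\Gamma_1$ has no exceptional balls for large $n$. Let $T\in\Gamma_1$.

Suppose first that $T$ is not tall. Choose $Q\supset\partial T$, and let $\Gamma\supset\Gamma_1$ be given by Lemma~\ref{L:bounded}. Generators of $\pi_1Q$ are represented in $M_n-\Gamma$ by loops of bounded length at a common thick point. These loops can be pushed into the thick part with their lengths staying bounded. The natural map is $2$-Lipschitz there, so the holonomies of $M_n-\Gamma_1$ are also bounded on $\pi_1Q$. Their images are discrete and non-elementary, so the injectivity radius at the basepoint is bounded below. Hence the marked shape of the cusp of $T$ converges. Since $T$ is long, its meridians leave every finite set of slopes on $\partial T\subset\GG$, and their normalized lengths tend to infinity.

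Suppose next that $T$ is tall, and use the natural map $M_n'-\Gamma_1\to M_n-\Gamma_1$. There is an unbounded number of disjoint balls of definite radius, centered on $\partial T$ and far from the exceptional balls. Their images are disjoint embedded balls of definite size. Through each image runs a loop of bounded length representing the longitude of $T$, which is parabolic. So these balls lie at bounded distance from the boundary torus of the corresponding cusp of the thin part. The area $a_n$ of this torus therefore tends to infinity, while the length $l_n$ of its longitude stays bounded. The meridian meets the longitude once, so its normalized length is at least $\sqrt{a_n}/l_n\to\infty$.
\end{proof}

\subsection{The model map}

\begin{proof}[Proof of Theorem~\ref{T:closed}]
Suppose the theorem fails, and choose $M_n$ for which the best biLipschitz constants tend to infinity. We construct homeomorphisms $G_n\colon\MM_n\to M_n$ with bounded constants, which is a contradiction.

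\emph{Step 1: away from a bounded set.} Fix a large $k$, and call a tube \emph{large} if $w\ge k$. Apply Lemma~\ref{L:natural} to $M_n'\to M_n$, with $\epsilon'$ and $\delta$ small in terms of $k$. Composing with the map of Proposition~\ref{P:drilled} defines $G_n$ on the complement of the large tubes and the cutting tubes. Let $B_n$ be the union of the blocks near the exceptional balls or the cutting pants, together with the adjacent tubes that are not large. By Theorem~\ref{T:gap}, $B_n$ contains boundedly many blocks.

Let $x\notin B_n$ lie on the boundary of a large tube. The shortest loop at $x$ has holonomy close to a parabolic, and the natural map is $C^1$-close to an isometry on the unit ball about a lift of $x$. So the image of this loop has nearly the same holonomy. The map is injective near $x$, so it also nearly preserves the injectivity radius. Hence, near $x$, the image of the boundary of the tube is $C^1$-close to the boundary of a Margulis tube of $M_n$. We push it radially onto that boundary. The same comparison, read backwards, shows that no other point outside $B_n$ is sent into a Margulis tube whose core length tends to zero.

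If the boundary of a large tube misses $B_n$, it is now mapped homeomorphically to the boundary of a Margulis tube. The meridians correspond, since both generate the kernel of the map to $\pi_1M_n$. We extend $G_n$ over the tube by (B1). So far $G_n$ is a uniformly locally biLipschitz embedding, defined outside $B_n$ and the tubes that meet $B_n$.

\emph{Step 2: in the limit.} The sets $B_n$ lie in compact subsets of finitely many limits $\GG$, whose base blocks move apart from one another. Fix one of these limits. Let $M_\infty$ be as in Proposition~\ref{P:limit}, and let $M^0_\infty$ be the complement of its cusps. We construct a homeomorphism $G_\infty\colon\GG\to M^0_\infty$ that agrees with $\lim G_n$ outside a compact set. If $\GG$ is compact, it is the complement of the long tubes in $M_n$, and the proof of Proposition~\ref{P:limit} identifies it with $M^0_\infty$. So assume that $\GG$ is not compact.

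Choose $Q$ so large that $G_n$ is defined outside it. Each component of $\GG-Q$ contains a parallel copy of a sheet. On the non-elementary group of that sheet the holonomies converge, and $G_n$ is Lipschitz, so the image of the sheet stays at bounded distance from the basepoint. Thus the $G_n$ converge to a locally biLipschitz embedding $G_\infty\colon\GG-Q\to M_\infty^0$, which takes boundary to boundary. It is proper, because it is injective and distorts volume by a bounded factor. The target and its boundary components are aspherical. So $G_\infty$ extends over $Q$ to a map of pairs inducing the injection of Proposition~\ref{P:limit}.

A point of the image outside $G_\infty(Q)$ has exactly one preimage. So $G_\infty$ has degree one and is surjective. Choose $Q'$ containing $G_\infty^{-1}(G_\infty(Q))$ in its interior. Then $Q''=G_\infty(Q')$ is a compact submanifold, and $G_\infty$ is a homeomorphism over the closure of its complement. Every component of that complement carries a nontrivial subgroup of $\pi_1M_\infty$, so $Q''$ is irreducible.

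The map $Q'\to Q''$ is $\pi_1$-injective, has degree one, and is a homeomorphism on the frontier. On each annulus of $Q'\cap\partial\GG$ it is homotopic rel boundary to a homeomorphism, and on each torus it is homotopic to a covering. By Waldhausen's theorem \cite[Theorem~6.1]{Wal}, it is homotopic rel frontier to a covering, and hence to a homeomorphism. By (B2) we may take this homeomorphism to be biLipschitz.

\emph{Step 3: back to the sequence.} Geometric convergence gives nearly isometric embeddings of larger and larger compact parts of $M^0_\infty$ into $M_n$. They can be chosen to take cusp boundaries to boundaries of Margulis tubes \cite[\S2]{BCM}. Compose them with $G_\infty$. On compact sets outside $Q'$, the distance between this composition and $G_n$ tends to zero, so we can splice the two maps by (B2). We do this for each of the finitely many limits $\GG$.

Now $G_n$ is a local homeomorphism, locally biLipschitz with bounded constant, and it induces the natural map on fundamental groups. It is defined outside finitely many long tubes $T$, and it takes each $\partial T$ to the boundary of a Margulis tube by a covering map. If $T$ is not tall, this covering is a homeomorphism by Step~2. If $T$ is tall, it is injective outside a set of bounded area while the area of $\partial T$ tends to infinity, so it is again a homeomorphism. As before it preserves meridians, and we extend by (B1).

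The resulting map $\MM_n\to M_n$ is a covering that induces the natural isomorphism of fundamental groups. It is therefore a homeomorphism in the required homotopy class, and its biLipschitz constant is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:torus}]
We run the same argument for doubles $M_n=DN_n$, with two additions.

First, the mirror of $\MM_n$ is a union of cutting pants and annuli crossing tubes. So it meets each limit $\GG$ in a compact, properly embedded, incompressible surface. The image of this surface under $G_\infty$ is properly homotopic to the corresponding part of the limit of the totally geodesic surfaces $\partial N_n$. The latter is embedded, since it is fixed by the limit of the reflections. By \cite[Corollary~5.5]{Wal} the two surfaces are isotopic. After changing $G_\infty$ on a compact set and using (B2), we may assume that it takes mirror to mirror. We then restrict $G_n$ to the half $\MM_{f_n}$.

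Second, we must extend over the long half-tubes along the mirror. A half-tube of radius $R$ is the product of a hyperbolic half-disk with a circle, whose length at radius $r$ is $\asymp\cosh r/\cosh R$. After a bounded isotopy, the map between the boundary annuli has the form $(s,z)\mapsto(a(s),z+\sigma(s))$, with $a$ biLipschitz, $\sigma$ Lipschitz, and $\sigma(0)=0$. Extend $a$ over the half-disk as in the Beurling--Ahlfors extension, averaging at radius $r$ over arcs of length $e^{R-r}$. Extend $\sigma$ to be constant on radii, and cut it off for $r\le1$. Its gradient is at most a constant times $\cosh R/\cosh r$, so the extended map is uniformly biLipschitz.
\end{proof}

\section{Lengths and volumes}\label{S:apps}

\begin{proof}[Proof of Theorem~\ref{T:length}]
By Theorem~\ref{T:torus} we may measure lengths in $\MM_f$. A sufficiently short essential loop in $\MM_f$ lies in a tube or half-tube with $w>D$. It is homotopic to a power of the core, which is a simple closed curve in $S$, and it is no shorter than the core. This proves the first assertion.

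Two curves of $S$ are homotopic in $N$ only if they lie in the same $f$-orbit. So by Proposition~\ref{P:tubes}(1), the only tube in which $\gamma$ can be very short is that of its first interval. If $h(\gamma)+t(\gamma)$ is bounded, then Proposition~\ref{P:tubes}(2) and \eqref{E:tube} show that both sides of the estimate are $\asymp1$. Otherwise $\gamma$ occurs in the path, its first tube has $w\asymp h(\gamma)+t(\gamma)$, and \eqref{E:tube} gives the estimate. For $\gamma\in\nu_\pm$ we use the doubled tube. Its meridian is perpendicular to its longitude by symmetry, so $w\asymp h(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:volume}]
By Theorem~\ref{T:gap} and Proposition~\ref{P:one},
\[
\Vol(M)=\sum_i\Vol(\overline M_{f_i})+\sum_X\Vol(X')+O(1).
\]
By \eqref{E:FKLL}, $\Vol(\overline M_{f_i})\asymp\tau(f_i)$. By Brock's theorem \cite{Bro}, or by Theorem~\ref{T:BCM} and the distance formula, $1+\Vol(X')\asymp1+\dP(P_X,P'_X)$. The volumes of $M$ and of each $\overline M_{f_i}$ have a universal positive lower bound, so the additive errors can be absorbed.
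\end{proof}

\end{document}
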